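\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}[1]{\lVert #1\rVert}

\title{Optimal $+2$ spanners under one failure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Parter (DISC 2014) constructed a $+2$ spanner with $\tilde{O}(n^{5/3})$ edges that tolerates the failure of one vertex or edge of an unweighted $n$-vertex graph. Bil\`o, Grandoni, Gual\`a, Leucci, and Proietti (ESA 2015) removed the logarithmic factors and reached $\tilde{O}(n^{3/2})$ edges with the larger stretch $+4$. For stretch $+2$, the gap between $O(n^{5/3})$ and the fault-free lower bound $\Omega(n^{3/2})$ has remained open.

In this work, we close the gap: every unweighted graph has a $+2$ spanner with $O(n^{3/2})$ edges that tolerates any single vertex or edge failure. For polynomially bounded weights, we obtain the local stretch $+(2+\eps)W$ with $\tilde{O}(n^{3/2}/\eps)$ edges. This weighted bound builds on the sampling scheme of Woodruff (ICALP 2010) in the weighted form given by La and Le (2024). Our main tool for both bounds is a small single-source structure that serves every replacement path not already served by fault-free shortest-path trees. For any constant number $f\geq 2$ of edge failures, we construct $+2$ spanners with $\tilde{O}(n^{2-1/(2^{f-1}+1)})$ edges, a size previously known only with stretch $+4$. We also show that three failures require $\Omega(n^{11/7})$ edges.
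\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be an undirected graph with $n$ vertices. A spanning subgraph $H$ is a \emph{$+\beta$ spanner} of $G$ if $d_H(s,t)\leq d_G(s,t)+\beta$ for all $s,t$. It \emph{tolerates $f$ edge (vertex) faults} if $H-F$ is a $+\beta$ spanner of $G-F$ for every set $F$ of at most $f$ edges (vertices).

Without faults, stretch $+2$ is fully understood in unweighted graphs. The construction of Aingworth, Chekuri, Indyk, and Motwani~\cite{ACIM99}, sharpened by Elkin and Peleg~\cite{EP04}, uses $O(n^{3/2})$ edges. Incidence graphs of projective planes show that this is optimal: they have $\Omega(n^{3/2})$ edges and girth $6$, so no edge can be dropped.

Fault-tolerant additive spanners were first studied by Braunschvig, Chechik, Peleg, and Sealfon~\cite{BCPS15}, who handled $f$ edge faults with stretch $+O(f)$. For one edge or vertex fault, Parter~\cite{Par14} obtained stretch $+2$ with $\tilde{O}(n^{5/3})$ edges\footnote{We use $\tilde{O}$ to suppress factors polylogarithmic in $n$.} and stretch $+6$ with $\tilde{O}(n^{3/2})$ edges. Bil\`o et al.~\cite{BGGLP15} improved the first size to $O(n^{5/3})$ and the second stretch to $+4$. Later work has treated more faults~\cite{BGPV17,BP21} and mixed $(\alpha,\beta)$ stretch~\cite{PPT26}. To our knowledge, $O(n^{5/3})$ is still the best bound for stretch $+2$ and one fault, and it was open whether a single fault makes $+2$ spanners any larger.

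The exponent $5/3$ is the limit of the known approach. That approach keeps the edges at vertices of degree below $d$, dominates the other vertices by about $n/d$ centers, and preserves all distances from the centers under every fault. The last step needs $\Theta(n^2/\sqrt{d})$ edges in the worst case~\cite{PP13}, which balances $nd$ at $d=n^{2/3}$. Our first result avoids this cost and answers the question.

The result extends to weighted graphs, where additive stretch is measured in units of edge weight~\cite{ABSKS20,EGN21,LL24}. Given a fault $\phi$, let $W_{st}$ be the smallest possible weight of the heaviest edge on a shortest $s$--$t$ path in $G-\phi$. Stretch $+cW$ means that $d_{H-\phi}(s,t)\leq d_{G-\phi}(s,t)+cW_{st}$ for all $s,t,\phi$.

\begin{theorem}\label{thm:one}
Let $G$ be an undirected graph with $n$ vertices.
\begin{enumerate}
\item If $G$ is unweighted, it has a $+2$ spanner with $O(n^{3/2})$ edges that tolerates one vertex or edge fault.
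\item If $G$ has weights in $[1,U]$ and $\eps\in(0,1]$, it has a $+(2+\eps)W$ spanner with $O(\eps^{-1}n^{3/2}\log^2 n\log(2U))$ edges that tolerates one vertex or edge fault.
\end{enumerate}
\end{theorem}

By the girth bound, Item 1 is optimal up to a constant factor, and the exponent $3/2$ in Item 2 is optimal.

For $f$ faults, Bodwin, Grandoni, Parter, and Vassilevska Williams~\cite{BGPV17} constructed $+2$ spanners with $\tilde{O}(n^{2-1/(2^f+1)})$ edges. For $f=2$, the preservers of Gupta and Khan~\cite{GK17} lower this to $O(n^{7/4})$. Bodwin and Parter~\cite{BP21} replaced $2^f$ by $2^{f-1}$ for edge faults, at the price of stretch $+4$. We attain their exponent with stretch $+2$, and we show that Theorem~\ref{thm:one} does not extend to three faults.

\begin{theorem}\label{thm:many}
The following hold for unweighted undirected graphs with $n$ vertices.
\begin{enumerate}
\item For every constant $f\geq 2$, every graph has a $+2$ spanner with $\tilde{O}(n^{2-1/(2^{f-1}+1)})$ edges that tolerates $f$ edge faults. For $f=2$, the size is $\tilde{O}(n^{5/3})$.
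\item There are graphs in which every $+2$ spanner that tolerates three edge faults has $\Omega(n^{11/7})$ edges.
\end{enumerate}
\end{theorem}

All our constructions run in polynomial time, and the one in Item 1 of Theorem~\ref{thm:one} is deterministic. We do not determine the optimal size for $f\geq 2$. In particular, $\tilde{O}(n^{3/2})$ edges might suffice for two faults.

\subsection{Techniques}

\subsubsection{One fault}

Our weighted construction uses the scheme of Woodruff~\cite{Woo10}, which La and Le~\cite{LL24} carried over to weighted graphs. After the $d$-light initialization of Ahmed et al.~\cite{ABSKS20}, a shortest path with $\ell$ missing edges has $\Omega(d\ell)$ neighbors. A sample of $\tilde{O}(n/(d\ell))$ vertices contains one of them, so each sampled vertex can be given a budget proportional to $\ell$. The budget is spent on paths that are shortest subject to a constraint. The path to be approximated, extended by one edge to the sampled vertex, meets the constraint and thus bounds the length of what is bought.

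Both of our one-fault constructions use a different constraint. Call a vertex or edge a \emph{gate} between $v$ and $y$ if all nearly shortest $v$--$y$ walks use it. Gates are a bounded-length analogue of dominators. For a sampled vertex $v$, a fault $\phi$, and a replacement path that starts next to $v$ with a missing edge, there are three cases.
\begin{itemize}
\item If $\phi$ is not a gate, it increases the distance only slightly. We store one last edge per target for each possible increase.
\item If $\phi$ is a gate and the path avoids the earlier gates, we may as well avoid all gates. This constraint does not depend on which gate failed, so $O(1)$ last edges per target suffice.
\item If the path uses an earlier gate, then a fault-free shortest-path tree rooted near its \emph{other} end passes through the same gate. That tree replaces the beginning of the path, including the missing edge.
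\end{itemize}
The hard instances of~\cite{PP13} fall in the third case, which needs no additional edges.

In weighted graphs, the increase in the first case has to be rounded, and each missing edge may incur a rounding error. The budget pays for this: with $O(\ell/\eps)$ edges per target, we can round to multiples of about $\eps W/\ell$. We track the errors by adding a small surcharge to missing edges, a device of Al-Dhalaan~\cite{Ald21} that is also used in~\cite{LL24}. In unweighted graphs there is no rounding, and a single scale is enough. Storing only last edges, and preferring detours that branch early, are ideas from the work on fault-tolerant BFS structures~\cite{PP13,Par15}.

\subsubsection{Multiple faults}

We follow a replacement path until the spanner offers no next edge. Using doubly exponential radii as in~\cite{BGPV17}, we arrange that this can only happen close to the target or close to $f-1$ of the faults. We then guess those faults by deleting random edges, in the manner of Weimann and Yuster~\cite{WY13}. Only edges near the current vertex are deleted, so even a long path survives with good probability. One fault remains, and the argument above handles it.

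\section{Preliminaries}\label{sec:prelim}

Edge weights are positive. An \emph{element} is a vertex or an edge, and a walk \emph{avoids} an element if it does not contain it. We write $|P|$ for the total weight of a walk $P$, $P[a,b]$ for its part between $a$ and $b$, and $\odot$ for concatenation. Given an initial subgraph $H_0$, an edge of $G$ is \emph{missing} if it is not in $H_0$.

The \emph{$d$-light initialization} of $G$ contains the $d$ lightest edges at each vertex, or all its edges if there are fewer. Their other endpoints are the \emph{light neighbors} of that vertex. If an edge $e$ is outside the initialization, then each endpoint of $e$ has $d$ light neighbors, joined to it by edges of weight at most $w(e)$.

We use three lemmas. The first is the neighborhood lemma of Ahmed et al.~\cite{ABSKS20}, adjusted for a fault.

\begin{lemma}\label{lem:nbr}
Let $d\geq 2$, let $\phi$ be an element, and let $P$ be a shortest path in $G-\phi$. Take any $\ell$ edges of $P$ outside the $d$-light initialization of $G$. There are at least $d\ell/12$ vertices $v$ such that $v$ is a light neighbor of an endpoint $r$ of one of these edges, and $(v,r)$ is an edge of $G-\phi$.
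\end{lemma}

\begin{lemma}[\cite{BGGLP15}]\label{lem:cluster}
For integers $f,d\geq1$, one can find a set of at most $(f+1)n/d$ \emph{centers} and a subgraph $H_0$ with at most $(d+f+1)n$ edges, such that every endpoint of a missing edge is joined in $H_0$ to $f+1$ centers assigned to it.
\end{lemma}

\begin{lemma}[Restoration lemma~\cite{ABKCM02}]\label{lem:restore}
Let $G$ be unweighted and undirected, and let $F$ be a set of at most $f$ edges. Any two vertices connected in $G-F$ are joined by a shortest path of $G-F$ that is a concatenation of at most $f+1$ shortest paths of $G$.
\end{lemma}

Lemmas~\ref{lem:nbr} and~\ref{lem:cluster} are proved in the Appendix.

\section{A single-source structure}\label{sec:source}

Fix a graph $G$, a source $v$, a subgraph $H_0$, and numbers $\eta,\tau\geq0$. We only consider the component of $v$. The \emph{cost} $\cost{Q}$ of a walk $Q$ is $|Q|$ plus $\eta$ for each traversal of a missing edge. Let $T$ be a tree of cheapest paths from $v$, and let $\pi_y$ be its path to $y$. The \emph{slack} of a $v$--$y$ walk $Q$ is $\cost{Q}-\cost{\pi_y}$. By the triangle inequality, a prefix of a walk has no more slack than the walk.

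We also fix a finite set $\Lambda\subseteq[0,\tau]$ with the following property:
\begin{equation}\label{eq:grid}
\text{if a walk from $v$ has slack $\sigma\leq\tau$, then $\sigma\leq\lambda\leq\sigma+\eta$ for some $\lambda\in\Lambda$.}
\end{equation}

A \emph{gate} of $y$ is an element, other than $v$ and $y$, that lies on every $v$--$y$ walk of slack at most $\tau$. All gates of $y$ lie on $\pi_y$. We order the elements of $\pi_y$ from $v$ to $y$.

A \emph{detour} to $y$ is a path $\pi_y[v,p]\odot S$, where $p\neq y$, the path $S$ goes from $p$ to $y$ and shares no element with $\pi_y$ except $p$ and $y$, and the last edge of $S$ is missing. We call $p$ its \emph{branch point}.

\begin{algorithm}[h]
\caption{The structure $K(v)$}\label{alg:source}
Start with the edges of $T$. For each vertex $y\neq v$, add the last edge of each of the following paths, when it exists.
\begin{enumerate}
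\item For each $\lambda\in\Lambda$: among the detours to $y$ of slack at most $\lambda$, one with the earliest branch point.
\item For each $j\in\{0,1,2\}$: a cheapest $v$--$y$ path that avoids every gate of $y$ after the first $j$ gates.
\end{enumerate}
\end{algorithm}

Algorithm~\ref{alg:source} returns at most $(|\Lambda|+4)n$ edges and needs polynomially many shortest-path computations. For the rest of the section, fix a fault $\phi\neq v$. Let $D(y)$ be the distance from $v$ to $y$ in $(H_0\cup K(v))-\phi$, measured with the original weights.

\begin{lemma}\label{lem:nongate}
If $\phi$ is not a gate of $y$, then $D(y)\leq\cost{Q}$ for every $v$--$y$ walk $Q$ that avoids $\phi$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is a cheapest such walk. It is then a path of slack $\sigma\leq\tau$. We use induction on $\cost{Q}$. The induction hypothesis applies to the endpoint of every proper prefix of $Q$, because that prefix avoids $\phi$ and has slack at most $\tau$.

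If $\pi_y$ avoids $\phi$, then $D(y)\leq|\pi_y|\leq\cost{Q}$. If the last edge of $Q$ is in $H_0$, we apply induction to the previous vertex and append that edge. So assume that $\phi$ lies on $\pi_y$ and that the last edge of $Q$ is missing. Let $p$ be the last vertex of $Q$ before $y$ that lies on $\pi_y$.

If $p$ comes after $\phi$ on $\pi_y$, then $\pi_y[p,y]$ is a cheapest $p$--$y$ path and avoids $\phi$. Hence
\[
D(y)\leq D(p)+|\pi_y[p,y]|\leq\cost{Q[v,p]}+\cost{Q[p,y]}=\cost{Q}.
\]

Otherwise $p$ comes before $\phi$. The path $Q[p,y]$ is not a single edge of $\pi_y$, since that edge would be $\phi$. So $\pi_y[v,p]\odot Q[p,y]$ is a detour of slack at most $\sigma$. Take $\lambda$ from~\eqref{eq:grid}, and let $Q^*$ be the detour chosen for $\lambda$ in Step 1. Its branch point is no later than $p$, so it avoids $\phi$. Also $\cost{Q^*}\leq\cost{Q}+\eta$. Its last edge $(y',y)$ is missing, and therefore
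\[
\cost{Q^*[v,y']}=\cost{Q^*}-w(y',y)-\eta\leq\cost{Q}-w(y',y).
\]
This prefix avoids $\phi$ and has slack at most $\lambda\leq\tau$, so induction applies to $y'$. As $(y',y)\in K(v)$, we get $D(y)\leq D(y')+w(y',y)\leq\cost{Q}$.
\end{proof}

Now suppose that $\phi$ is a gate of some vertex, so that $\phi$ belongs to $T$. Let $b=\phi$ if $\phi$ is a vertex. If $\phi$ is an edge, let $b$ be its endpoint farther from $v$ in $T$.

\begin{lemma}\label{lem:gates}
Let $\phi$ be a gate of $y$, and let $\psi\neq v$ be an element before $\phi$ on $\pi_y$. Then $\psi$ is a gate of $y$ if and only if it lies on every $v$--$b$ walk of slack at most $\tau$.
\end{lemma}

\begin{proof}
If such a $v$--$b$ walk avoids $\psi$, appending $\pi_y[b,y]$ gives a $v$--$y$ walk of the same slack that avoids $\psi$. Conversely, every $v$--$y$ walk of slack at most $\tau$ contains $\phi$. It thus has a prefix of slack at most $\tau$ that ends at $b$.
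\end{proof}

Hence the list of gates before $\phi$ is the same for all vertices that have $\phi$ as a gate. Let $B$ be this list without its first two entries; $B$ is empty if the list has at most two entries.

\begin{lemma}\label{lem:gate}
Suppose that $\phi$ is a gate of some vertex. Then $D(y)\leq\cost{Q}$ for every vertex $y$ and every $v$--$y$ walk $Q$ that avoids $\phi$ and all elements of $B$.
\end{lemma}

\begin{proof}
It suffices to consider simple paths $Q$, and we use induction on $\cost{Q}$. By Lemma~\ref{lem:nongate}, we may assume that $\phi$ is a gate of $y$. If $Q$ contains a vertex $p\neq y$ that comes after $\phi$ on $\pi_y$, we apply induction to $Q[v,p]$ and append $\pi_y[p,y]$, as before.

Otherwise $Q$ avoids every gate of $y$ after $\phi$. This includes the gates that are edges, since the first endpoint of such an edge is either $\phi$ or a vertex after $\phi$ other than $y$. Let $j$ be the minimum of $2$ and the number of gates before $\phi$. The gates of $y$ after the first $j$ are the elements of $B$, the fault $\phi$, and the gates after $\phi$. Thus $Q$ is a candidate in Step 2 for this $j$. The chosen path $Q^*$ avoids $\phi$ and $B$, and $\cost{Q^*}\leq\cost{Q}$. We apply induction to $Q^*$ without its last edge and append that edge, which is in $K(v)$.
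\end{proof}

The following consequence is the property of $K(v)$ on which the later sections rely.

\begin{lemma}\label{lem:main}
Let $(v,r)$ be an edge of cost at most $\tau$, and let $P$ be an $r$--$z$ path such that $(v,r)\odot P$ avoids $\phi$. At least one of the following holds.
\begin{enumerate}
\item[(a)] $D(z)\leq\cost{(v,r)\odot P}$.
\item[(b)] $P$ has a vertex $p\notin\{v,r,z\}$ such that every $v$--$z$ walk in $G$ of slack at most $\tau$ visits $p$, and avoids $\phi$ up to its first visit to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) fails. By Lemmas~\ref{lem:nongate} and~\ref{lem:gate}, $\phi$ is a gate of $z$, and $(v,r)\odot P$ contains some $\psi\in B$.

If the edge $(v,r)$ is a gate of $z$, it is the first gate. If $r$ is a gate of $z$, then $(v,r)\odot\pi_z[r,z]$ has slack at most $\tau$, so the only possible gate before $r$ is the edge $(v,r)$. Hence neither $r$ nor $(v,r)$ is in $B$. It follows that $\psi$ lies on $P$ and that $\psi$, or one of its endpoints if it is an edge, is a vertex $p\notin\{v,r\}$. Since $\psi$ comes before $\phi$ and $P$ avoids $\phi$, the vertex $p$ comes strictly before $b$ on $\pi_z$. In particular, $p\notin\{b,z\}$.

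Take any $v$--$z$ walk of slack at most $\tau$ and cut it at its first visit to $b$. By Lemma~\ref{lem:gates}, this prefix contains $\psi$ and hence $p$. It can contain $\phi$ only as its last vertex or its last edge. Since $p\neq b$, statement (b) follows.
\end{proof}

\section{\texorpdfstring{$+2$}{+2} spanners under one fault}\label{sec:unweighted}

We now prove Item 1 of Theorem~\ref{thm:one}. In an unweighted graph, let $K_4(v)$ denote the output of Algorithm~\ref{alg:source} with an empty initial subgraph, $\eta=0$, $\tau=4$, and $\Lambda=\{0,1,2,3,4\}$. Property~\eqref{eq:grid} holds because slacks are integers. The structure $K_4(v)$ has at most $9n$ edges and contains a BFS tree $T_v$ rooted at $v$.

\begin{algorithm}[h]
\caption{$+2$ spanners under one fault}\label{alg:two}
\begin{enumerate}
\item Apply Lemma~\ref{lem:cluster} with $f=1$ and $d=\lceil\sqrt n\rceil$, and set $H\gets H_0$.
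\item For each center $c$, add $K_4(c)$ to $H$.
\end{enumerate}
\end{algorithm}

\begin{theorem}
Algorithm~\ref{alg:two} outputs a $+2$ spanner with $O(n^{3/2})$ edges that tolerates one vertex or edge fault.
\end{theorem}

\begin{proof}
We begin with the stretch. Fix a fault $\phi$ and vertices $s,t$ connected in $G-\phi$. Among the shortest $s$--$t$ paths of $G-\phi$, let $P$ have the fewest edges outside $H$. If it has none, we are done. Otherwise let $x$ be the start of the first such edge and $z$ the end of the last one. Both $x$ and $z$ have two centers. Choose a center $c$ of $x$ such that $(c,x)$ is an edge of $H-\phi$, and choose any center $c'$ of $z$.

Apply Lemma~\ref{lem:main} to the source $c$, the edge $(c,x)$, and the path $P[x,z]$. Suppose that (b) holds with a vertex $p$. The walk $(c,x)\odot T_{c'}[x,c']\odot(c',z)$ has length
\[
2+d_G(x,c')\leq d_G(c,z)+4,
\]
so it visits $p$. Since $p\notin\{c,x,z\}$, the vertex $p$ lies on $T_{c'}[x,c']$, and $T_{c'}[x,p]$ avoids $\phi$. This is a shortest path of $G$ contained in $H$. Substituting it for $P[x,p]$ gives a shortest $s$--$t$ path of $G-\phi$ with fewer edges outside $H$, a contradiction.

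Thus (a) holds, and
\[
d_{H-\phi}(s,t)\leq|P[s,x]|+1+d_{H-\phi}(c,z)+|P[z,t]|\leq|P|+2.
\]

For the size, $H_0$ has $O(n^{3/2})$ edges, and each of the at most $2\sqrt n$ centers adds at most $9n$ edges.
\end{proof}

\section{\texorpdfstring{$+(2+\eps)W$}{+(2+eps)W} spanners under one fault}\label{sec:weighted}

Next we prove Item 2 of Theorem~\ref{thm:one}. The fault-free trees now go into the initial subgraph. The sources are then sampled at a separate rate for each scale of the number of missing edges.

\begin{algorithm}[h]
\caption{$+(2+\eps)W$ spanners under one fault}\label{alg:weighted}
\begin{enumerate}
\item Set $d\gets\lceil\sqrt n\rceil$. Greedily find a set $R$ of $O(n\log n/d)$ vertices that contains a light neighbor of every vertex of degree more than $d$.
\item Let $H_0$ be the union of the $d$-light initialization and a shortest-path tree $T_c$ of $G$ for each $c\in R$. Set $H\gets H_0$.
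\item For $i=0,\ldots,\lfloor\log_2 n\rfloor$, form $D_i$ by taking each vertex independently with probability $\min\{1,72\ln n/(d2^i)\}$. Set $q_i\gets\lceil2^{i+2}/\eps\rceil$.
\item For each $i$, each $v\in D_i$, and each $W\in\{1,2,4,\ldots,2^{\lceil\log_2U\rceil}\}$, add to $H$ the structure $K(v)$ with initial subgraph $H_0$ and
\[
\eta=W/q_i,\qquad\tau=7W,\qquad\Lambda=\{0,\eta,2\eta,\ldots,7q_i\eta\}.
\]
\end{enumerate}
\end{algorithm}

\begin{theorem}
With probability at least $1-n^{-2}$, Algorithm~\ref{alg:weighted} outputs a $+(2+\eps)W$ spanner that tolerates one vertex or edge fault. The expected number of edges is $O(\eps^{-1}n^{3/2}\log^2n\log(2U))$.
\end{theorem}

\begin{proof}
Fix $s,t,\phi$ with $s$ and $t$ connected in $G-\phi$. Consider the shortest $s$--$t$ paths of $G-\phi$ whose missing edges all have weight at most $W_{st}$. Let $P$ be one with the fewest missing edges, and let $\ell$ be their number. This choice does not depend on the samples. If $\ell=0$, we are done. Otherwise let $2^i\leq\ell<2^{i+1}$, and let $W$ be the power of two with $W_{st}\leq W<2W_{st}$. For these parameters, $\ell\eta\leq\eps W_{st}$.

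The set $D_i$ misses all the vertices given by Lemma~\ref{lem:nbr} with probability at most $n^{-6}$. There are at most $n^4$ triples $(s,t,\phi)$, so with probability at least $1-n^{-2}$ this happens for none of them. We then have a missing edge $(r,r')$ of $P$ and a vertex $v\in D_i$ such that $(v,r)$ is an edge of $H_0-\phi$ of weight at most $W_{st}$. Exchanging $s$ and $t$ if necessary, assume that $r$ comes before $r'$ on $P$.

Let $x$ be the start of the first missing edge of $P$ and $z$ the end of the last one. They have light neighbors $c\in R$ and $c'\in R$, respectively, with $w(c,x),w(c',z)\leq W$. We apply Lemma~\ref{lem:main} to the edge $(v,r)$ twice, once in each direction along $P$. Since costs are at least weights, a $v$--$y$ walk $Q$ has slack at most $\cost{Q}-d_G(v,y)$.

First take the path $P[r,z]$, and suppose that (b) holds with a vertex $p$. The walk $(v,r)\odot T_{c'}[r,c']\odot(c',z)$ lies in $H_0$, so its cost is at most
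\[
2W+d_G(r,c')\leq d_G(v,z)+4W.
\]
Hence $p$ lies on $T_{c'}[r,c']$, and $T_{c'}[r,p]$ is a shortest path of $G$ contained in $H_0-\phi$. Substituting it for $P[r,p]$ removes the missing edge $(r,r')$ and adds no missing edge. This contradicts the choice of $P$.

Now take the path from $r$ back to $x$ along $P$, and suppose that (b) holds with a vertex $p$. The only missing edge of the walk $(v,r)\odot(r,r')\odot T_c[r',c]\odot(c,x)$ is $(r,r')$. Its cost is at most
\[
3W+\eta+d_G(r',c)\leq d_G(v,x)+6W+\eta\leq d_G(v,x)+\tau.
\]
Hence $p$ lies on $T_c[r',c]$, and $T_c[r',p]$ is a shortest path of $G$ contained in $H_0-\phi$. Substituting it for $P[p,r']$ again removes $(r,r')$, a contradiction.

So (a) holds in both directions, and
\begin{align*}
d_{H-\phi}(s,t)&\leq|P[s,x]|+d_{H-\phi}(v,x)+d_{H-\phi}(v,z)+|P[z,t]|\\
&\leq|P|+2w(v,r)+\ell\eta\\
&\leq d_{G-\phi}(s,t)+(2+\eps)W_{st}.
\end{align*}

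We turn to the size. The graph $H_0$ has $O(n^{3/2}\log n)$ edges. For fixed $i$ and $W$, the expected number of sources is $O(n\log n/(d2^i))$, and each adds $O(nq_i)=O(n2^i/\eps)$ edges. The factors $2^i$ cancel, leaving $O(\eps^{-1}n^{3/2}\log n)$ edges. There are $O(\log n\log(2U))$ pairs $(i,W)$.
\end{proof}

\section{Multiple edge faults}\label{sec:many}

\subsection{\texorpdfstring{$+2$ spanners with $\tilde{O}(n^{2-1/(2^{f-1}+1)})$ edges}{+2 spanners for f faults}}

Here we prove Item 1 of Theorem~\ref{thm:many}. The graph is unweighted, and hidden constants may depend on $f$. The distance from a vertex to an edge is its distance in $G$ to the nearer endpoint. Let $C$ be a sufficiently large constant, and set
\[
k=\max\bigl\{4,\lceil n^{1/(2^{f-1}+1)}\rceil\bigr\},\qquad k_i=k^{2^{i-1}},\qquad M_j=\prod_{i=1}^jk_i=k^{2^j-1}.
\]

\begin{algorithm}[h]
\caption{$+2$ spanners under $f$ edge faults}\label{alg:many}
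\begin{enumerate}
\item Apply Lemma~\ref{lem:cluster} with $f$ and $d=\lceil n/k\rceil$, and set $H\gets H_0$. Let $Z_f$ be the set of centers.
\item For $1\leq i<f$, form $Z_i$ by taking each vertex independently with probability $\min\{1,C\ln n/k_i\}$.
\item For each center $c$ and each $0\leq j<f$, draw a family $\mathcal G_j(c)$ of $\lceil CM_j\ln n\rceil$ independent subgraphs of $G$. To draw one, run rounds $i=1,\ldots,j$. In round $i$, mark each edge within distance $k_i+1$ of $c$ independently with probability $1/k_i$. Then delete all marked edges.
\item For each $c$, each $j$, and each $G'\in\mathcal G_j(c)$:
\begin{enumerate}
\item add $K_4(c)$, computed in $G'$, to $H$;
\item for each vertex $x$ to which $c$ is assigned and each $u\in Z_{j+1}$, add to $H$ the first edge of one shortest $x$--$u$ path of $G'$, if there is such an edge.
\end{enumerate}
\end{enumerate}
\end{algorithm}

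\begin{theorem}
With high probability, Algorithm~\ref{alg:many} outputs a $+2$ spanner that tolerates $f$ edge faults. The expected number of edges is $\tilde{O}(n^2/k)$.
\end{theorem}

\begin{proof}
We first identify the random events that we need. Consider vertices $x,t$ and a set $F$ of at most $f$ edges such that $x$ and $t$ are connected in $G-F$. Fix a shortest $x$--$t$ path $P$ of $G-F$ as in Lemma~\ref{lem:restore}, and suppose that its first edge is missing. Let $z$ be the end of its last missing edge. Fix centers $c$ of $x$ and $c'$ of $z$ with $(c,x),(c',z)\notin F$.

List $F$ as $e_1,e_2,\ldots$ in order of nondecreasing distance from $x$. Let $j\leq\min\{f-1,|F|\}$ be the largest integer such that $e_i$ is within distance $k_i$ of $x$ for all $i\leq j$. None of these choices depends on the random bits. The events are:
\begin{enumerate}
\item[(E1)] Some $G'\in\mathcal G_j(c)$ contains $P$, $(c,x)$, and $(c',z)$, but none of $e_1,\ldots,e_j$.
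\item[(E2)] If $j<f-1$ and $|P|\geq k_{j+1}/2$, then $Z_{j+1}$ contains one of the $\lceil k_{j+1}/2\rceil$ vertices that follow $x$ on $P$.
\end{enumerate}
A shortest path of $G$ has $O(k_i)$ edges within distance $k_i+1$ of $c$. By Lemma~\ref{lem:restore}, the same holds for $P$. So with probability $\Omega(1/k_i)$, round $i$ marks $e_i$ and none of the edges to be kept. One subgraph therefore satisfies (E1) with probability $\Omega(1/M_j)$. Both events fail with probability $n^{-\Omega(C)}$. By a union bound, we may assume that they hold for all of the $O(n^{2f+2})$ triples $(x,t,F)$.

Now fix $s,t,F$ with $s$ and $t$ connected in $G-F$. Call an edge \emph{good} for a vertex $x$ if it is the first edge of some shortest $x$--$t$ path of $G-F$. Start at $s$ and follow good edges of $H$ for as long as possible. If we reach $t$, we are done. Otherwise we stop at a vertex $x$ that has no good edge in $H$. The first edge of the path $P$ fixed for $(x,t,F)$ is then missing. Take $z,c,c',j,G'$ as above. It suffices to show that $d_{H-F}(x,t)\leq|P|+2$.

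Suppose that $j<f-1$. Every fault still present in $G'$ is at distance more than $k_{j+1}$ from $x$. Hence every walk from $x$ in $G'$ of length at most $k_{j+1}$ avoids $F$. If $|P|\geq k_{j+1}/2$, let $u$ be the vertex given by (E2). The $x$--$u$ path used in Step 4(b) is no longer than $P[x,u]$ and avoids $F$, so its first edge is good. This is a contradiction. Thus $|P|<k_{j+1}/2$, and $|P|+2\leq k_{j+1}$. Now go from $x$ to $c$, and then to $t$ along the BFS tree of $c$ in $G'$. This walk lies in $H$, has length at most $|P|+2$, and avoids $F$.

Suppose instead that $j=f-1$. Then $G'$ contains at most one fault. If it contains none, the same walk works. Otherwise let $\phi$ be that fault, and apply Lemma~\ref{lem:main} in $G'$ to $(c,x)$ and $P[x,z]$. Let $S$ be the shortest $x$--$c'$ path of $G'$ used in Step 4(b). The walk $(c,x)\odot S\odot(c',z)$ has slack at most $4$ in $G'$. If (b) held with a vertex $p$, then $S[x,p]$ would be a nonempty path that avoids $F$ and is no longer than $P[x,p]$. Its first edge would be good, a contradiction. So (a) holds. Since $G'-\phi$ contains no edge of $F$,
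\[
d_{H-F}(x,t)\leq1+\bigl(1+|P[x,z]|\bigr)+|P[z,t]|=|P|+2.
\]

Finally, we count the edges. Step 1 adds $O(n^2/k)$ edges and creates $O(k)$ centers. Step 4(a), together with Step 4(b) for $j=f-1$, adds
\[
\tilde{O}(nkM_{f-1})=\tilde{O}(nk^{2^{f-1}})=\tilde{O}(n^2/k)
\]
edges. For each $j<f-1$, Step 4(b) adds $\tilde{O}(n\cdot M_j\cdot n/k_{j+1})=\tilde{O}(n^2/k)$ edges in expectation.
\end{proof}

\subsection{\texorpdfstring{An $\Omega(n^{11/7})$ lower bound for three faults}{A lower bound for three faults}}

For Item 2 of Theorem~\ref{thm:many}, we join two of the trees used in the lower bounds for fault-tolerant BFS structures~\cite{PP13,Par15}. A rooted tree is a \emph{$g$-selector with margin $\mu$} if each leaf $y$ can be \emph{selected} by deleting at most $g$ edges. This means that $y$ stays connected to the root, and every other leaf that stays connected is deeper than $y$ by at least $\mu$.

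To build a $1$-selector with $h$ leaves, take a path $p_1,\ldots,p_h$ rooted at $p_1$. Attach to each $p_i$ a path of length $(\mu+1)(h-i)+1$. The $i$-th leaf has depth $h+\mu(h-i)$. It is selected by deleting $(p_i,p_{i+1})$, or by deleting nothing if $i=h$. The tree has $O(\mu h^2)$ vertices.

Next, take such a tree with margin $2h$, and attach a copy of the tree with margin $2$ at each of its leaves. Leaf depths within one copy differ by at most $2h-2$. The result is therefore a $2$-selector with margin $2$, with $h^2$ leaves and $O(h^3)$ vertices.

\begin{theorem}
For every integer $m\geq2$, there is a graph with $\Theta(m^7)$ vertices in which every $+2$ spanner that tolerates three edge faults has at least $m^{11}$ edges.
\end{theorem}

\begin{proof}
For $j=1,\ldots,m$, take a $1$-selector $A_j$ with $m^3$ leaves and a $2$-selector $B_j$ with $m^4$ leaves, both with margin $2$. Each has $O(m^6)$ vertices. Identify their roots into one vertex $\rho_j$. Join every leaf of every $A_j$ to all vertices of one common set $X$ of size $m^7$. Join every leaf of $B_j$ to all vertices of a separate set $Y_j$ of size $m^6$. For each $j$, there are $m^{10}$ edges between $A_j$ and $X$, and $m^{10}$ edges between $B_j$ and $Y_j$.

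Suppose that a subgraph $H$ omits an edge $(a,x)$ of the first kind and an edge $(b,y)$ of the second kind, for the same $j$. Let $F$ consist of the at most three edges that select $a$ in $A_j$ and $b$ in $B_j$.

In $G-F$, the distance from $\rho_j$ to $x$ is $\mathrm{depth}(a)+1$. Consider the first leaf of $A_j$ on a path from $\rho_j$ to $x$ in $H-F$. If this leaf is not $a$, it is deeper than $a$ by at least $2$. If it is $a$, the path needs at least three more edges, because the neighbors of $x$ are leaves and no two leaves are adjacent. Hence $d_{H-F}(\rho_j,x)\geq d_{G-F}(\rho_j,x)+2$. The same argument applies to $y$. Every $x$--$y$ path passes through $\rho_j$, so
\[
d_{H-F}(x,y)\geq d_{G-F}(x,y)+4.
\]
Thus, for each $j$, the spanner must keep all $m^{10}$ edges of one of the two kinds.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:nbr}]
We follow~\cite{ABSKS20}. List the edges as $e_1,\ldots,e_\ell$ along $P$. Call an index $j$ \emph{descending} if $j=1$ or $w(e_j)\leq w(e_{j-1})$. In one of the two orientations of $P$, at least $\ell/2$ indices are descending; we use that orientation. Let $r_j$ be the first endpoint of $e_j$. Let $L_j$ be the set of light neighbors $v$ of $r_j$ such that $(v,r_j)$ is an edge of $G-\phi$. Then $|L_j|\geq d-1$.

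Suppose that $L_i$ and $L_j$ intersect and that $j\geq i+3$. As $P$ is a shortest path of $G-\phi$,
\[
w(e_i)+w(e_{j-2})+w(e_{j-1})\leq|P[r_i,r_j]|\leq w(e_i)+w(e_j).
\]
So $w(e_j)>w(e_{j-1})$, and $j$ is not descending. Each vertex therefore belongs to $L_j$ for at most three descending indices $j$. The union of these sets has size at least $(d-1)\ell/6\geq d\ell/12$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
Call a vertex \emph{unsaturated} while it has fewer than $f+1$ assigned centers. As long as some vertex that is not a center has at least $d$ unsaturated neighbors, make it a center, assign it to all these neighbors, and put the connecting edges in $H_0$. There are at most $(f+1)n$ assignments, and hence at most $(f+1)n/d$ centers.

At the end, add every edge $(u,u')$ with $u$ unsaturated. If $u'$ is a center, this edge is already in $H_0$. Every other vertex $u'$ has fewer than $d$ unsaturated neighbors, so at most $nd$ edges are added. Both endpoints of each remaining edge have $f+1$ centers.
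\end{proof}

\end{document}
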